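\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\out}{out}
\newcommand{\General}{\textnormal{\textsc{General}}}
\newcommand{\Local}{\textnormal{\textsc{Local}}}
\newcommand{\Acyclic}{\textnormal{\textsc{Acyclic}}}
\newcommand{\Wide}{\textnormal{\textsc{Wide}}}
\newcommand{\Gap}{\textnormal{\textsc{Gap}}}

\title{Almost-Linear Bipartite Matching Under Demand Oracles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  In a bipartite graph with $n$ vertices on each side, a demand query names a
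  left vertex and an ordering of the right vertices, and returns the first
  neighbor of that vertex in the ordering.
  We give a Las Vegas algorithm that finds a maximum matching with
  $n^{1+o(1)}$ demand queries in expectation.
  The best previous bound was $O(n^{3/2})$, due to Nisan [SODA'21], who posed
  its improvement as the main open problem of the model.
  Since $\Omega(n)$ queries are necessary, our result determines the randomized
  query complexity up to an $n^{o(1)}$ factor.
  The algorithm is built around a buffered sweep that routes flow through an
  implicitly given acyclic network.
\end{abstract}

\section{Introduction}\label{sec:intro}

\paragraph{Bipartite Matching.}
Consider a market with a set $L$ of $n$ buyers and a set $R$ of $n$ items, in
which each buyer wants one item from a privately known list.
The lists form a bipartite graph, and serving as many buyers as possible means
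finding a maximum matching in it.
The graph can have $n^2$ edges, while a maximum matching and a vertex cover
certifying its optimality have size $O(n)$.
We study how many questions the buyers have to answer before such a pair is
found.

\paragraph{Oracle Model.}
The standard question in an auction is a \emph{demand query}~\cite{BN09}: we
announce prices to one buyer, who names her favorite item.
For matching, this amounts to giving a vertex $u \in L$ an ordering of $R$ and
receiving the first neighbor of $u$, if there is one~\cite{Nisan21}.
Only queries are counted, and all other computation is free.
The model is one-sided.
One query finds an item wanted by a given buyer, but finding a buyer who wants
a given item can take $n$ queries.

\paragraph{Prior Work.}
Nisan~\cite{Nisan21} observed that the ascending auction of Demange, Gale, and
Sotomayor~\cite{DGS86} and Bertsekas~\cite{Bertsekas88} finds a
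$(1-\epsilon)$-approximate matching with $O(n/\epsilon)$ demand queries, and
that an augmenting path costs $O(n)$ queries.
Balancing the two, in the manner of Hopcroft and Karp~\cite{HK73}, he obtained
an exact deterministic algorithm with $O(n^{3/2})$ queries.
He asked whether $o(n^{3/2})$ queries suffice, the known lower bound being the
trivial $\Omega(n)$ \cite[Open Problem~1]{Nisan21}.

The exponent $3/2$ also appeared in communication
protocols~\cite{IKLSW12,DNO14}.
Blikstad, van den Brand, Efron, Mukhopadhyay, and Nanongkai~\cite{BBEMN22}
removed it for two parties by a cutting-plane method, which also finds a maximum
matching with $O(n\log^2 n)$ OR queries on arbitrary sets of edges.
Each of their iterations searches the whole graph for a violated edge, and such
a search can cost $n$ demand queries.
They listed the demand query complexity as their first open problem.
The almost-linear-time flow algorithm of Chen et al.~\cite{CKLPPS22} reads every
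edge and so does not help either.
More recently, Mehra, Mukhopadhyay, and Shah~\cite{MMS26} proved trade-offs for
approximate matching with few rounds of demand queries, and noted that a
near-linear bound for the exact problem was still out of reach.

\paragraph{Our Result.}
We answer Nisan's question for randomized algorithms and determine the correct
exponent.
A more general statement appears as Theorem~\ref{thm:matching} in
Section~\ref{sec:prelim}.

\begin{theorem}\label{thm:result}
  A maximum bipartite matching can be found, with zero error, using
  $n^{1+o(1)}$ demand queries in expectation.
\end{theorem}

By binary search, the same bound holds for OR queries confined to the edges of
one left vertex.
It also gives a public-coin blackboard protocol with $n^{1+o(1)}$ bits when each
buyer is a separate party.

Our first ingredient resembles the buffering idea in Tu's algorithm for weighted matroid
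intersection~\cite{Tu22}.
To search a graph that is too expensive to construct, Tu keeps the recently
visited vertices in a buffer.
An ordinary step pays only for the buffer, and the rest of the graph is
consulted in one batch when the buffer overflows.
Our buffers hold flow.
We sweep once over an acyclic network, park recently injected flow in a buffer
close to where it entered, and move it onward in one batch when the buffer
overflows.
We use a cascade of buffers of doubling sizes, as in the logarithmic
method~\cite{BS80} and in dynamic expander pruning~\cite{NSW17}.
The sweep never has to look for the in-neighbors of a node.

The sweep does not produce an $st$-flow.
It produces a flow between two large sets of nodes, of the kind used in cut
improvement~\cite{AL08,OZ14}.
Our second ingredient is a cutting-plane method, in the spirit
of~\cite{BBEMN22} but with a new potential, in which a flow spread over $m$
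nodes is worth about $m$ cutting planes.
Finally, we pass from acyclic to general networks by adapting the DAG
projections of Haeupler, Jiang, and Saranurak~\cite{HJS26} to the query model.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Network.}
A \emph{network} $G$ has a set $V$ of \emph{inner nodes}, a source $s$, and a
sink $t$.
Its \emph{explicit} arcs have integer capacities and are given to the algorithm.
Its \emph{hidden} arcs have infinite capacity and lead from $L$ to $R$, where
$L$ and $R$ are given disjoint subsets of $V$.
Parallel arcs are allowed.
Loops, arcs entering $s$, and arcs leaving $t$ are always discarded.
Let $\Gamma(G)$ be the total explicit capacity, and call
$Z = |V| + \Gamma(G) + 4$ the \emph{size} of $G$.

A \emph{query} consists of a node $u \in L$ and an ordered list of nodes of $R$.
It reveals the hidden arc from $u$ to the earliest possible node of the list, or
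reports that there is none.
One demand query implements it.
The explicit arcs and the revealed arcs form the \emph{known subnetwork}.
We will derive networks from $G$ by copying nodes and keeping the hidden arcs
between prescribed pairs of copies.
A query to such a network is answered by one query to $G$.
Every call to a subroutine uses fresh random bits and ignores earlier answers
that are not part of its input.

\paragraph{Flows and Cuts.}
A \emph{cut} is a node set $S$ with $s \in S$ and $t \notin S$ that no hidden
arc leaves.
Its capacity $\capa(S)$ is the total capacity of the arcs leaving it.
The value of an $st$-flow $x$ is $|x|$.
Flows returned by our algorithms use known arcs only.
To \emph{route} a function $g$ on the nodes with \emph{congestion} $\kappa$ is
to give each node $v$ net outflow $g(v)$ while using each arc up to $\kappa$
times its capacity.

For an integral flow $x$, the \emph{residual network} $G_x$ keeps the hidden
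arcs, lowers each explicit capacity by $x(e)$, and adds an explicit reverse arc
of capacity $x(e)$ for every arc $e$.
A cut $S$ has capacity $\capa(S) - |x|$ in $G_x$.
Flow reaches $L$ only through explicit arcs, so $\Gamma(G_x) \le 2\Gamma(G)$.

\paragraph{Flow Problems.}
We work with three problems, each with an integer parameter $N \ge 1$.

\begin{description}
  \item[$\General(N)$.] Given a network with $|V| \le N$, find a maximum flow
    and a minimum cut.
  \item[$\Local(N)$.] Given a network and $\gamma > 0$ such that
    $\capa(\{s\}) \le N\gamma$ and all but at most $N$ inner nodes have arcs to
    $t$ of total capacity at least $\gamma$, find a maximum flow and a minimum
    cut. Here $|V|$ may be much larger than $N$.
  \item[$\Acyclic(N)$.] Given an acyclic network with $|V| \le N$, a topological
    order, and an integer $f \ge 1$, find either a cut of capacity less than $f$
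    or a flow of value at least $f/(C_0\log^3 Z)$. Here $C_0$ is a sufficiently
    large absolute constant.
\end{description}

We may take the returned flows to be integral, by recomputing a maximum flow in
the known subnetwork.
A number $a \ge 1$ is an \emph{exponent} of a problem if, for every
$\delta > 0$, some Las Vegas algorithm solves it with $O(N^a Z^\delta)$ expected
queries.
The hidden constant may depend on $\delta$.
Every network is an instance of $\Local(|V|+1)$ for large $\gamma$, so in all
three problems we may assume $N \le Z$.
It follows that a problem that has an exponent has a least one.

\paragraph{Flow Algorithms.}
The first lemma is breadth-first search, as in~\cite{Nisan21}: each query either
finds a new node or finishes an old one.
The other two are also elementary.

\begin{lemma}\label{lemma:search}
  Given a set $Y$ of explicit arcs, $O(|V|)$ queries suffice to find all nodes
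  reachable from $s$ without using $Y$.
\end{lemma}

\begin{lemma}[See Appendix~\ref{appendix}]\label{lemma:boost}
  Let $\Delta \ge 0$ and $\kappa \ge 1$.
  Suppose that a procedure, given a residual network $G_x$ and a positive
  integer $f$ with $\Delta/2 \le f \le \capa_G(\{s\})$, returns either a cut of
  $G_x$ of capacity less than $f$ or an integral flow in $G_x$ of value at
  least $f/\kappa$.
  Then $O(\kappa\log Z)$ calls yield an integral flow $x$ and a cut $S$ of $G$
  with $\capa(S) - |x| \le \Delta$.
\end{lemma}

\begin{lemma}[See Appendix~\ref{appendix}]\label{lemma:trivial}
  $\General$ has exponent $2$ and $\Local$ has exponent $3$.
\end{lemma}

\subsection{The Framework}

Our algorithm goes around the following cycle of reductions.

\begin{theorem}\label{thm:main}
  The following statements hold.
  \begin{enumerate}[label=(\roman*)]
    \item\label{M1} If $\Local$ has exponent $b$, then $\Acyclic$ has exponent
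      $2 - 1/b$.
    \item\label{M2} If $\General$ has exponent $a$ and $\Local$ has exponent
      $b \ge a$, then $\Local$ has exponent $1 + a - a/b$.
    \item\label{M3} If $\Acyclic$ has exponent $a$, then so does $\General$.
  \end{enumerate}
\end{theorem}

Each trip around the cycle lowers any exponent larger than $1$.

\begin{theorem}[Bipartite Matching]\label{thm:matching}
  $\General$ has exponent $1$.
  In particular, for every $\delta > 0$, a Las Vegas algorithm finds a maximum
  matching and a minimum vertex cover of a bipartite graph with
  $O(n^{1+\delta})$ expected demand queries.
\end{theorem}

\begin{proof}
  Let $b$ be the least exponent of $\Local$, which exists by
  Lemma~\ref{lemma:trivial}.
  By~\ref{M1} and~\ref{M3}, $a = 2 - 1/b$ is an exponent of $\General$.
  If $b > 1$, then $a < b$, and~\ref{M2} gives $\Local$ the exponent
  $1 + \frac{a}{b}(b-1) < b$, a contradiction.
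  Hence $a = b = 1$.

  For matching, let the edges be hidden arcs from $L$ to $R$, and add unit arcs
  from $s$ to $L$ and from $R$ to $t$.
  This network has size $O(n)$.
  An integral maximum flow is a maximum matching, and a minimum cut $S$ gives
  the minimum vertex cover $(L \setminus S) \cup (R \cap S)$.
\end{proof}

Taking the best of these algorithms for each $n$ gives
Theorem~\ref{thm:result}.
It remains to establish Theorem~\ref{thm:main}.

\section{The Algorithm}

All three reductions use the lemma of Section~\ref{sec:wide}.
Every network that they construct has size $Z^{O(1)}$ after its capacities are
scaled to integers, as we check in Section~\ref{sec:bounding}.
Since $\delta$ is arbitrary, this growth does not affect exponents, and neither
do factors of $\polylog Z$.

\subsection{Wide Flows}\label{sec:wide}

Fix a set $X \subseteq V$ of \emph{terminals}.
For $U \subseteq X$ and $c > 0$, let $G\langle U, c\rangle$ be $G$ with
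additional arcs of capacity $c$ from $s$ to each node of $U$ and from each node
of $X \setminus U$ to $t$.
A flow is easier to find in this network, because it may start and end at many
places.
The next lemma turns such flows into a flow of $G$.

\begin{lemma}\label{lemma:wide}
  Let $c > 0$, $N \ge m > 0$, and $Z \ge \max(|V| + 4, N/m)$ be real numbers.
  Assume that a set containing $s$ but not $t$ has at most $N$ terminals
  whenever the explicit arcs leaving it have capacity at most $cm$.
  Let $\Wide$ be a procedure that, given $U \subseteq X$ with $|U| \le 2N$,
  either aborts or returns a flow of value at least $cm$ in
  $G\langle U, c\rangle$.
  Then, with $O(\frac{N}{m}\polylog Z)$ expected calls to $\Wide$ and no other
  queries, we either see a call abort or find an integral flow in $G$ of value
  $\Omega(cm/\log^3 Z)$.
\end{lemma}

We maintain a distribution over the small cuts that have not been refuted yet,
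and order the terminals by their probability of lying on the source side.
We choose $U$ to be a prefix of this order.
The flows returned by $\Wide$ are evidence against the order, and we show that
they force the distribution to change near many of their endpoints.
A convex potential limits the total amount of such change.

\paragraph{Potential.}
Let $\delta_0$ be the largest power of two not exceeding $m/(64N)$, and set
\[
  \ell = \ln(2Z), \quad k = \log_2\frac{1}{\delta_0} = O(\ell), \quad
  \beta = \frac{1}{4\ell}, \quad \Lambda = 144\ell, \quad
  F = \frac{cm}{1280k^2\Lambda}.
\]
Let $H$ be the known subnetwork.
A cut of $H$ is \emph{cheap} if its capacity is at most $F$.
For a distribution $\mu$ over cheap cuts $S$, define
\[
  p(u) = \Pr[u \in S], \qquad q(u,v) = \Pr[u \in S,\ v \notin S], \qquad
  d(u,v) = q(u,v) + q(v,u).
\]
These are linear in $\mu$.
Both $q$ and $d$ satisfy the triangle inequality, and
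$q(u,v) - q(v,u) = p(u) - p(v)$.
By assumption, $\sum_{u \in X} p(u) \le N$.
Let $\mathcal{D}$ be the set of powers of two in $[\delta_0/(36\ell), 1]$.
For $u \in X$ and $D \in \mathcal{D}$, let
\begin{align}
  \Phi_{u,D} &= \ln \sum_{w \in V \cup \{s,t\}}\ \sum_{\xi = \pm 1}
    \exp\left(-\frac{d(u,w) + \xi\beta\,(p(u) - p(w))}{D}\right),
    \label{eq:phi}\\
  \Psi_u &= p(u)^2 + \sum_{D \in \mathcal{D}}
    \max\bigl(0,\ \Phi_{u,D} + 8\ell\,p(u) - \ell\bigr), \label{eq:psi}
\end{align}
and let $\Psi = \sum_{u \in X}\Psi_u$.
Every term of~\eqref{eq:psi} is convex in $\mu$.
Every summand of~\eqref{eq:phi} is at most $1$, with equality for $w = u$.
Hence $0 \le \Phi_{u,D} \le \ell$ and
$0 \le \Psi \le (1 + 8\ell|\mathcal{D}|)N = O(N\ell^2)$.
A \emph{center} of $H$ is a distribution minimizing $\Psi$.

Let $\mu$ be a center of $H$, and let $\mu'$ be a center of a later known
subnetwork $H' \supseteq H$.
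Primes indicate quantities defined by $\mu'$.
The midpoint $\bar\mu = (\mu + \mu')/2$ is supported on cheap cuts of $H$, so
$\Psi(\bar\mu) \ge \Psi(\mu)$ and
\begin{equation}\label{eq:gap}
  \Psi(\mu') - \Psi(\mu) \ \ge\
  \sum_{u \in X}\bigl(\Psi_u(\mu) + \Psi_u(\mu') - 2\Psi_u(\bar\mu)\bigr).
\end{equation}
Each term on the right is non-negative.
Call $u \in X$ \emph{stable} if its term is at most $\eta^2$, where
$\eta = 1/(115200\,\ell^2)$.
We also regard $s$ and $t$ as stable.

\begin{claim}[See Appendix~\ref{appendix}]\label{claim:stable}
  Every stable node $u$ has $|p'(u) - p(u)| \le 1/16$.
  If $u$ and $v$ are stable terminals with $p(v) \ge 1/4$ and
  $p(u) - p(v) \ge \delta_0/2$, then $q'(u,v) \ge (p(u) - p(v))/\Lambda$.
\end{claim}

It follows that the old order of the stable nodes is compatible with the new
arcs, in the following sense.

\begin{claim}\label{claim:heights}
  There is a real function $z$ on the nodes such that
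  \begin{enumerate}[label=(\alph*)]
    \item $z(u) \ge p(u)$ for every stable $u$ with $p(u) > 1/2$,
    \item $z(v) \le p(v) + \delta_0/2$ for every stable $v$ with
      $p(v) \le 5/8$, and
    \item $z$ does not decrease along hidden arcs of $H'$, and
      $\sum \capa(u,v)\max(0, z(u) - z(v)) \le \Lambda F$, where the sum is over
      the explicit arcs.
  \end{enumerate}
\end{claim}

\begin{proof}
  Let $z(w)$ be the maximum of $p(u) - \Lambda q'(u,w)$ over all stable $u$ with
  $p(u) > 1/2$, which include $s$.
  Property~(a) is immediate.
  The triangle inequality gives $z(u) - z(v) \le \Lambda q'(u,v)$ for all nodes
  $u, v$.
  This implies~(c), since $q'$ vanishes on the hidden arcs of $H'$ and
  $\sum\capa(u,v)\,q'(u,v)$ is the expected capacity of a cheap cut.

  For~(b), consider any $u$ in the maximum defining $z(v)$.
  If $u = s$ or $p(v) < 1/4$, then $p(u) - p(v) \ge 1/4$.
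  Hence $q'(u,v) \ge p'(u) - p'(v) \ge 1/8$ and $p(u) - \Lambda q'(u,v) \le 0$.
  Otherwise $u$ and $v$ are terminals and $p(v) \ge 1/4$.
  Then either $p(u) < p(v) + \delta_0/2$, or Claim~\ref{claim:stable} gives
  $p(u) - \Lambda q'(u,v) \le p(v)$.
\end{proof}

\paragraph{Algorithm of Lemma~\ref{lemma:wide}.}
For $D > 0$, let $j_D = \lceil C_1k\ell/D\rceil$, and let $M = C_2\ell^8$, where
$C_1$ and then $C_2$ are chosen as sufficiently large constants.
We stop as soon as a call aborts or $H$ has no cheap cut.
In the latter case, an integral maximum flow of $H$ has value more than $F$, as
required.
Until then we proceed in \emph{epochs}.
An epoch fixes a center $\mu$ of the current $H$ and repeats the following
\emph{draw}.
\begin{itemize}
  \item Choose $\theta \in [1/2, 5/8)$ uniformly at random, and call $\Wide$ on
    $U = \{u \in X \mid p(u) > \theta\}$. Note that $|U| \le 2N$.
  \item Add the revealed arcs to $H$ and compute a center $\mu'$ of the result.
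\end{itemize}
If $\Psi(\mu') - \Psi(\mu) \ge jm/M$ after the $j$-th draw, the epoch ends and is
\emph{successful}.
If this has not happened after $j_{\delta_0}$ draws, the epoch ends and is
\emph{wasted}.

\begin{proof}[Proof of Lemma~\ref{lemma:wide}]
  We show that, whatever happened before it, an epoch is wasted with probability
  at most $1/(2j_{\delta_0})$.
  This suffices for the following reason.
  The minimum of $\Psi$ never decreases, so the successful epochs contain
  $O(N\ell^2M/m)$ draws in total.
  The last epoch contains at most $j_{\delta_0} = O(N\ell^2/m)$ draws.
  The wasted epochs directly preceding any other epoch contain at most one draw
  in expectation.

  Consider one draw.
  Scale its flow to value exactly $cm$, decompose it into paths, and remove the
  additional arcs of $G\langle U, c\rangle$.
  Each path now leads in $G$ from some $u \in U \cup \{s\}$ to some
  $v \in (X \setminus U) \cup \{t\}$, and each terminal is an endpoint of at most
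  $c$ units of flow.
  The \emph{depth} of the path is $\max(p(u) - \theta,\ \theta - p(v)) < 1$.
  A path of depth less than $\delta_0$ starts at a terminal with
  $\theta < p(u) < \theta + \delta_0$.
  The expected number of such terminals is at most
  $2N \cdot 8\delta_0 \le m/4$.
  So with probability at least $1/2$, these paths carry at most $cm/2$ units.
  In that case there is a $D \in \{\delta_0, 2\delta_0, \ldots, 1/2\}$ such that
  the paths with depth in $[D, 2D)$ carry at least $cm/(2k)$ units.
  The least such $D$, when one exists, is the \emph{type} of the draw.
  An aborted draw has type $1/2$.

  The draws of an epoch are independent and identically distributed.
  Fix a type $D$ that has probability at least $1/(2k)$.
  Divide $[1/2, 5/8)$ into $1/D$ \emph{cells} of length $D/8$.
  A cell is \emph{rich} if type $D$ has probability at least $1/(4k)$ given that
  $\theta$ lies in the cell.
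  There are at least $1/(4kD)$ rich cells.
  Among $j_D$ draws, every rich cell receives a draw of type $D$, except with
  probability
  \[
    \frac1D\left(1 - \frac{D}{4k}\right)^{j_D}
    \le 128Z\,e^{-C_1\ell/4} \le \frac{1}{2j_{\delta_0}}.
  \]
  Suppose that every rich cell receives such a draw, that the epoch reaches draw
  $j_D$, and that the algorithm does not stop there.
  We show that the epoch is then successful.

  Let $B$ be the set of unstable terminals after draw $j_D$, and let $z$ be given
  by Claim~\ref{claim:heights}.
  Taking the rich cells in a suitable residue class modulo $40$, we obtain
  $r \ge 1/(160kD)$ draws of type $D$ whose thresholds
  $\theta_1, \ldots, \theta_r$ are more than $4D$ apart.
  From these draws keep the paths with depth in $[D, 2D)$.
  No terminal is an endpoint of kept paths in two different draws.
  Thus the kept paths with two stable endpoints carry at least
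  $rcm/(2k) - c|B|$ units.

  Take such a path from $u$ to $v$ in the $i$-th draw.
  By~(a) and~(b), the interval $[z(v), z(u)]$ contains
  $[\theta_i + \delta_0/2,\ \theta_i + D]$ or
  $[\theta_i - D + \delta_0/2,\ \theta_i]$.
  Hence, along the path, $z$ descends through a part of
  $I_i = [\theta_i - D, \theta_i + D]$ of length at least $D/2$.
  The intervals $I_i$ are disjoint, and the flow of each draw respects the
  capacities.
  Therefore~(c) gives
  \[
    \left(\frac{rcm}{2k} - c|B|\right)\frac{D}{2} \le \Lambda F,
    \qquad\text{and so}\qquad
    |B| \ge \frac{m}{320k^2D} - \frac{m}{640k^2D} = \frac{m}{640k^2D}.
  \]
  By~\eqref{eq:gap}, we get
  $\Psi(\mu') - \Psi(\mu) \ge \eta^2|B| \ge j_Dm/M$.
\end{proof}

\subsection{Buffered Sweep}\label{sec:sweep}

We now implement $\Wide$ in acyclic networks, with $X = V$.

\begin{lemma}\label{lemma:sweep}
  Suppose that $\Local$ has exponent $b$.
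  Consider an instance of $\Acyclic(N)$ with $f \le \Gamma(G)$ and a set
  $U \subseteq V$.
  Let $T \le 2N$ be a positive integer power of two, or $1$, and let
  $\tau = \log_2 T + 1$ and $\lambda = f/T$.
  For every $\delta > 0$, with $O((N + T^b)Z^\delta)$ expected queries we can
  find either a cut of $G$ of capacity less than $f$ or a flow of value at least
  $f/2$ in $G\langle U, 2\tau\lambda\rangle$.
\end{lemma}

We visit the nodes against the direction of the arcs and let those in $U$ inject
flow.
Following each injection all the way out of $U$ would be too expensive.
Instead, visited nodes offer a little storage, and new flow is parked in any
available slot of the smallest buffer.
When a buffer overflows, its whole content is moved to the next one.
Almost all slots of a buffer are nearly empty, so each move is a local problem
whose parameter is proportional to the amount moved.
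A node of $U$ offers only half as much storage as it has injected.
This forces half of the flow to leave $U$.

\begin{proof}[Proof of Lemma~\ref{lemma:sweep}]
  We visit the nodes other than $t$ in reverse topological order, with $s$ last.
  A node becomes \emph{live} when its visit begins and may later become
  \emph{dead}.
  There are \emph{buffers} $B_0, \ldots, B_{\tau-1}$.
  A node that is live at the end of its visit receives one \emph{slot} in each
  buffer, and a slot stores at most $\lambda$ units.
  The \emph{load} of $B_i$ is the amount stored in its slots at live nodes.

  We maintain values $x(e)$ on the arcs, within their capacities, such that the
  net outflow of every node other than $t$ equals the amount it has injected
  minus the amount it stores.
  A \emph{residual arc} is an arc with spare capacity or the reverse of an arc
  with $x(e) > 0$.
  The following invariants hold before every injection.
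  \begin{enumerate}[label=(\Roman*)]
    \item\label{I1} The load of each $B_i$ is less than $2^i\lambda$.
    \item\label{I2} No residual arc leaves the set of dead nodes, and $x$
      vanishes on arcs incident to unvisited nodes other than $t$.
  \end{enumerate}

  The basic operation is a \emph{push into $B_i$}.
  It is applied when $B_i$ has load less than $2^i\lambda$ and some live nodes
  offer amounts of total at most $2^i\lambda$.
  We form a network whose inner nodes are the live nodes, with the residual arcs
  among them and from them to $t$.
  A new source has an arc to each offering node, with the offered amount as its
  capacity.
  Each live node with a slot in $B_i$ has an arc to $t$ whose capacity is the
  free space of that slot.
  At most $2^{i+1}$ of these slots are more than half full, and only the node
  being visited has no slot.
  We therefore have an instance of $\Local(2^{i+1} + 1)$ with
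  $\gamma = \lambda/2$.
  We solve it, update $x$ and the slots according to the maximum flow, and
  declare the nodes in the minimum cut dead.

  A node whose offer is not routed in full lies in every minimum cut, and so it
  dies.
  A push also preserves Invariant~\ref{I2}.
  Indeed, it changes no arc incident to a node that is already dead or to an
  unvisited node other than $t$.
  The maximum flow saturates the arcs leaving the minimum cut and avoids those
  entering it, so no residual arc leads from a newly dead node to a live node or
  to $t$.
  By the order of the visits, no residual arc leads to any other unvisited node.

  A visit to a node of $V \setminus U$ only creates its slots.
  In a visit to $u \in U \cup \{s\}$, we repeat the following two steps while $u$
  is live, at most $2\tau$ times if $u \in U$ and without limit if $u = s$.
  \begin{enumerate}
    \item\label{step1} \emph{Inject.} Let $u$ offer $\lambda$ new units and push
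      them into $B_0$. The part that is routed counts as injected. If the total
      injected so far is at least $f$, end the sweep.
    \item \emph{Flush.} For $i = 0, 1, \ldots$, as long as the load of $B_i$ is
      at least $2^i\lambda$, let the live nodes offer the contents of their slots
      in $B_i$ and push them into $B_{i+1}$. Whatever is not routed stays in its
      slot.
  \end{enumerate}
  Before $B_i$ is flushed, it had load less than $2^i\lambda$ and then received
  at most $2^i\lambda$ units.
  So the push into $B_{i+1}$ meets its precondition.
  Afterwards $B_i$ has load zero, because every node with a remainder is dead.
  The last buffer is never flushed, since its load is less than
  $f = 2^{\tau-1}\lambda$ as long as the sweep continues.
  Thus Invariant~\ref{I1} is restored.

  Suppose that the sweep ends in Step~\ref{step1} with a total of $I \ge f$ units
  injected.
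  A node of $U$ that has slots survived its visit.
  It therefore injected exactly $2\tau\lambda$ units, and it stores at most
  $\tau\lambda$.
  Hence at most $I/2$ units are stored in $U$.
  Decompose $x$ into cycles and paths from the injections to the slots and to
  $t$.
  The paths that end in $V \setminus U$ or at $t$ carry at least $f/2$ units, and
  they form a flow in $G\langle U, 2\tau\lambda\rangle$.

  Otherwise, the sweep ends when $s$ dies, with fewer than $f$ units injected.
  By Invariant~\ref{I2}, the dead nodes form a cut whose capacity equals its net
  outflow.
  This is at most the amount injected, and so it is less than $f$.

  It remains to count queries.
  Each injection routes $\lambda$ units or kills its node, so there are
  $O(N + T)$ injections, each an instance of $\Local(3)$.
  Each flush of $B_i$ removes at least $2^i\lambda$ units from its load, and
  fewer than $f$ units have entered $B_i$ by the time of its last flush.
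  So $B_i$ is flushed at most $T/2^i$ times.
  The expected number of queries is
  \[
    O(Z^{\delta/2}) \cdot
    \Bigl(N + T + \sum_{i=0}^{\tau-2}\frac{T}{2^i}\,2^{ib}\Bigr)
    = O\bigl((N + T^b)Z^\delta\bigr). \qedhere
  \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\ref{M1}]
  If $f > \Gamma(G)$, return the cut $\{s\}$.
  Otherwise let $T$ be the power of two in $[N^{1/b}, 2N^{1/b})$.
  Apply Lemma~\ref{lemma:wide} with $X = V$, $c = 2\tau\lambda$,
  $m = T/(4\tau)$, and $4Z$ in place of $Z$, so that $cm = f/2$.
  Implement $\Wide$ by Lemma~\ref{lemma:sweep}, aborting if it finds a cut.
  We obtain that cut or a flow of value $\Omega(f/\log^3 Z)$.
  There are $O(N^{1-1/b}\polylog Z)$ expected calls, and each makes
  $O(NZ^\delta)$ expected queries.
\end{proof}

\subsection{Localization}\label{sec:local}

An instance of $\Local(N)$ has a minimum cut with $O(N)$ nodes, but we do not
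know which nodes they are.
Lemma~\ref{lemma:wide} lets us find them in batches of size $m$.

\begin{proof}[Proof of Theorem~\ref{thm:main}\ref{M2}]
  We use Lemma~\ref{lemma:boost} with $\Delta = 0$ and $\kappa = O(\log^3 Z)$.
  So consider a residual network $G' = G_x$ and a positive integer
  $f \le N\gamma$.
  Since $|x| \le N\gamma$, all but $3N$ inner nodes still have capacity at least
  $\gamma/2$ to $t$.
  A set avoiding $t$ whose outgoing explicit capacity is at most $f$ therefore
  has at most $5N$ inner nodes.
  Let $m = \lceil N^{a/b}\rceil$ and $c_0 = f/m$.
  We apply Lemma~\ref{lemma:wide} to $G'$ with $X = V$, $c = c_0$, and $5N$ in
  place of $N$.
  Our procedure $\Wide$ will abort only with a cut of $G'$ of capacity less than
  $f$.

  Let $U$ with $|U| \le 10N$ be given.
  With one query per node of $U \cap L$, greedily find a maximal matching among
  the hidden arcs from $U$ to $V \setminus U$.
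  If it has at least $m$ arcs, send $c_0$ units along each and return.
  Otherwise, form $S$ from $U \cup \{s\}$ by removing the tails of the matching
  and adding its heads.
  By maximality, and since $L$ and $R$ are disjoint, $S$ is a cut.

  For a cut $A$ of $G'$, its capacity in $G'\langle U, c\rangle$ is
  \[
    \val_c(A) = \capa(A) + c\,|U \setminus A| + c\,|(A \cap V) \setminus U|.
  \]
  Start with the least $c \in \{c_0, 2c_0, 4c_0, \ldots\}$ that is at least
  $\Gamma(G')$.
  Then $\val_c(S) \le 3cm$, and we maintain this inequality while repeating the
  following steps.
  \begin{enumerate}
    \item Merge $S$ into the source of $G'\langle U, c\rangle$.
      The source then has capacity at most $3cm$, and only the at most $3m$ nodes
      of $U \setminus S$ may lack capacity $c$ to $t$.
      Solve this instance of $\Local(3m)$ to obtain a cut $S_1 \supseteq S$ with
      $\val_c(S_1) \le 3cm$.
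    \item Merge all nodes outside $S_1$ into the sink of
      $G'\langle U, c\rangle$.
      At most $|U| + 3m \le 13N$ inner nodes remain.
      Solve this instance of $\General(13N)$ to obtain a cut
      $S_2 \subseteq S_1$.
    \item If $\val_c(S_2) \ge cm$, return a flow as described below.
      Otherwise, if $c = c_0$, abort with the cut $S_2$, whose capacity is less
      than $f$.
      Otherwise set $S \gets S_2$ and $c \gets c/2$.
  \end{enumerate}
  Both merges produce valid networks, because no hidden arc leaves $S$ or $S_1$.

  Suppose that $\val_c(S_2) \ge cm$.
  Let $H$ be the known subnetwork of $G'\langle U, c\rangle$, and let $A$ be any
  cut of $H$.
  The maximum flows found in the first two steps use only arcs of $H$.
  Hence $\capa_H(A \cup S_1) \ge \val_c(S_1)$ and
  $\capa_H(A \cap S_1) \ge \val_c(S_2)$.
  By submodularity of cut capacity,
  \[
    \capa_H(A) \ge \capa_H(A \cup S_1) + \capa_H(A \cap S_1) - \capa_H(S_1)
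    \ge \val_c(S_2) \ge cm.
  \]
  So $H$ contains a flow of value $cm$.
  Multiplying it by $c_0/c$ gives the required flow in
  $G'\langle U, c_0\rangle$.

  There are $O(\log Z)$ values of $c$, so a call to $\Wide$ makes
  $O((N^a + m^b)Z^\delta) = O(N^aZ^\delta)$ expected queries.
  The expected number of calls overall is $O(N^{1-a/b}\polylog Z)$.
\end{proof}

\subsection{Removing Cycles}\label{sec:cycles}

This reduction follows the plan of Haeupler, Jiang, and Saranurak~\cite{HJS26}.
A hierarchy of directed expanders (see also~\cite{BBST24}) lets us unroll a
network into an acyclic one.
The flows needed to build the hierarchy are computed recursively with a larger
additive error.
Their reduction reads the entire graph, so we give a complete version for hidden
arcs, in which Lemma~\ref{lemma:wide} handles the top of the hierarchy.

Fix $\epsilon \le 1/20$ with $1/\epsilon$ a positive integer.
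In this subsection $Z$ is the size of the original input, and
\[
  K = \lceil Z^{\epsilon^2}\rceil, \qquad \sigma = \lceil Z^{\epsilon}\rceil,
  \qquad k = 3/\epsilon^2.
\]
By Lemma~\ref{lemma:trivial}, we may assume that $Z$ is large in terms of
$\epsilon$.
In particular, $K$ exceeds each of the quantities of the form
$2^{O(k)}\polylog Z$ that occur below.
Constants in exponents are absolute.
We split every explicit arc into parallel arcs of unit capacity.

Let $\Gap(h)$ be the problem of finding an integral flow $x$ and a cut $S$ with
$\capa(S) - |x| \le \Gamma(G)/h$.
We reduce $\Gap(\sigma h)$ to $\Gap(h)$ and $\Acyclic$, for $h \le Z^2$.
The first tool is an expander decomposition based on the cut-matching game.

\begin{lemma}[See Appendix~\ref{appendix}]\label{lemma:decompose}
  Let $G$ have $N$ inner nodes and total explicit capacity $\Gamma$, and let $Y$
  be a set of explicit arcs.
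  We can compute a set $Y'$ of explicit arcs and an ordered partition of
  $V \cup \{s, t\}$ with the following properties.
  \begin{enumerate}[label=(\alph*)]
    \item $|Y'| \le |Y|/K + 3K^6\Gamma/h$.
    \item Every arc outside $Y'$ lies inside a part or leads from an earlier part
      to a later one.
    \item For a node $v$ in a part $P$, let $\deg(v)$ count the arcs of
      $Y \setminus Y'$ that lie inside $P$ and are incident to $v$.
      Every $g : P \to \mathbb{R}$ with sum zero and $|g(v)| \le \deg(v)$ can be
      routed along known arcs inside $P$ with congestion $K^5$.
  \end{enumerate}
  The only queries are made by calls to $\Gap(h)$.
  Each call has at most $N + 2$ inner nodes and total explicit capacity at most
  $3K^4\Gamma$, and all calls together have at most $K^3(N+2)$ inner nodes.
\end{lemma}

\paragraph{Unrolled Network.}
Let $Y_1$ be the set of all explicit arcs.
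For $i = 1, \ldots, k$, apply Lemma~\ref{lemma:decompose} to $Y_i$ to obtain
$Y_{i+1}$ and an ordered partition $\mathcal{P}_i$.
As $K^k \ge h$, property~(a) gives $|Y_{k+1}| \le 7K^6\Gamma/h$.

For a node set $Q$, we define a list $\Pi_i(Q)$ of copies of nodes of $Q$ and of
new nodes called \emph{hubs}.
The list $\Pi_0(Q)$ has one copy of each node of $Q$, with those in $L$ first.
For $i \ge 1$, the list $\Pi_i(Q)$ is the concatenation, over the parts
$P \in \mathcal{P}_i$ that meet $Q$ in their given order, of the blocks
\[
  \Pi_{i-1}(P \cap Q), \quad \text{a new hub of level } i, \quad
  \Pi_{i-1}(P \cap Q),
\]
where the two halves of a block use separate copies.
For each arc $e = (u,v)$ of $Y_i \setminus Y_{i+1}$ inside $P \cap Q$, we add unit
arcs from the copies of $u$ in the first half to the hub, and from the hub to the
copies of $v$ in the second half.
We say that these arcs \emph{represent} $e$.

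The \emph{unrolled network} has the nodes of $\Pi_k(V \cup \{s,t\})$ and the arcs
at the hubs.
In addition, for every arc $e = (u,v)$ of $G$, it has an arc of the same kind
representing $e$ from each copy of $u$ to each later copy of $v$.
The list is a topological order, and every node has $2^k$ copies.

\begin{claim}\label{claim:lift}
  Consider a $uv$-path in $G$ that stays in $Q$ and avoids $Y_{i+1}$.
  Then every occurrence of $\Pi_i(Q)$ contains a path from a copy of $u$ to a
  copy of $v$, all of whose arcs represent arcs of the given path.
\end{claim}

\begin{proof}
  For $i = 0$ the path has no explicit arc, so it is a single node or a single
  hidden arc, and the claim is clear.
  Let $i \ge 1$.
  By~(b), the path traverses parts of $\mathcal{P}_i$ in order.
  An arc between two parts is represented between all copies of its ends in the
  two blocks, so it suffices to treat the portion inside one part $P$.
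  If the portion avoids $Y_i$, apply induction in the first half of the block.
  Otherwise, apply induction in the first half to the subpath before its first
  arc of $Y_i$, and in the second half to the subpath after its last such arc.
  Those two arcs are represented at the hub, which joins the two paths.
\end{proof}

\begin{lemma}\label{lemma:step}
  Let $f \ge \Gamma/(4\sigma h)$ be a positive integer.
  Given the unrolled network, we can find a cut of $G$ of capacity less than $f$
  or an integral flow in $G$ of value at least $f/K^8$.
  This takes $\sigma K^{O(1)}$ expected calls to $\Acyclic(KN)$ and $O(N)$
  further queries.
\end{lemma}

\begin{proof}
  If $f > \Gamma$, return $\{s\}$.
  Otherwise, let $G^\circ$ be $G$ with each arc $e \in Y_{k+1}$ subdivided by a
  node $v_e$, and let $X$ be the set of these nodes.
  Then $|X| \le 28K^6\sigma f$.
  We apply Lemma~\ref{lemma:wide} to $G^\circ$ with $c = 1$, $m = f/K^7$, and
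  $\max(|X|, m)$ in place of $N$.
  It makes $\sigma K^{O(1)}$ expected calls and, unless one aborts, yields a flow
  of value at least $f/K^8$.

  To implement $\Wide(U)$, give the unrolled network a source $s^*$ and a sink
  $t^*$.
  Add arcs of capacity $f$ from $s^*$ to the copies of $s$ and from the copies of
  $t$ to $t^*$.
  For $e = (u,v) \in Y_{k+1}$, add unit arcs representing $e$ from $s^*$ to all
  copies of $v$ if $v_e \in U$, and from all copies of $u$ to $t^*$ otherwise.
  There are at most $(k+1)2^k(N+2) \le KN$ inner nodes.
  Call $\Acyclic$ with target $f$.

  Suppose that it returns a cut.
  Only unit arcs leave this cut, and they represent a set $Y^*$ of fewer than $f$
  arcs of $G$.
  Every $st$-path of $G^\circ$ has a subpath from $U \cup \{s\}$ to
  $(X \setminus U) \cup \{t\}$ with no terminal in its interior.
  By Claim~\ref{claim:lift}, this subpath yields an $s^*t^*$-path whose unit arcs
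  represent arcs of the original path, apart possibly from arcs of capacity $f$
  at its ends.
  Hence $Y^*$ meets every $st$-path of $G$.
  Lemma~\ref{lemma:search} then gives a cut of capacity less than $f$, and we
  abort.

  Otherwise, we have a flow of value at least $f/K$.
  Identify all copies of each node, and let the flow on the unit arcs at $s^*$
  and $t^*$ start or end at the corresponding terminals.
  We still have to replace the flow through the hubs.
  The hubs of level $i$ transfer flow only within parts of $\mathcal{P}_i$.
  Each copy of a node $v$ has at most $\deg(v)$ arcs to or from these hubs, where
  $\deg$ refers to level $i$.
  By~(c), all these transfers can be routed along known arcs with congestion
  $2^kK^5$.
  We obtain a flow of the same value in $G^\circ\langle U, 1\rangle$ with
  congestion at most $4^k + 2^k + k2^kK^5 \le K^6$.
  Dividing it by $K^6$ leaves value at least $m$.
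\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\ref{M3}]
  By Lemma~\ref{lemma:trivial}, we may assume $a \le 2$.
  We construct algorithms for $\Gap(\sigma^j)$, $0 \le j \le 1/\epsilon$, that
  make at most $q_jN^a$ expected queries on networks with at most $N$ inner
  nodes.
  The zero flow and the cut $\{s\}$ solve $\Gap(1)$, so $q_0 = 0$.

  To solve $\Gap(\sigma h)$ for $h = \sigma^j$, use Lemma~\ref{lemma:boost} with
  $\Delta = \Gamma(G)/(\sigma h)$ and $\kappa = K^8$.
  Each call has $f \ge \Delta/2 \ge \Gamma(G_x)/(4\sigma h)$, so we can answer it
  by unrolling $G_x$ and applying Lemma~\ref{lemma:step}.
  Unrolling costs at most $kK^3q_j(N+2)^a$ expected queries.
  If we use the algorithm for $\Acyclic$ with a sufficiently small $\delta$, then
  Lemma~\ref{lemma:step} costs $\sigma K^{O(1)}N^a$.
  Thus $q_{j+1} \le K^{O(1)}(q_j + \sigma)$, and
  \[
    q_{1/\epsilon} \le \sigma K^{O(1/\epsilon)} = Z^{O(\epsilon)}.
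  \]
  On the original input, $\sigma^{1/\epsilon} > \Gamma(G)$, so the flow and the
  cut returned by $\Gap(\sigma^{1/\epsilon})$ are optimal.
  Since $\epsilon$ can be arbitrarily small, $a$ is an exponent of $\General$.
\end{proof}

\subsection{Bounding the Numbers}\label{sec:bounding}

We finish by checking that each reduction only constructs networks of size
$Z^{O(1)}$.

In Lemma~\ref{lemma:sweep}, multiplying by $T \le 2Z$ makes all capacities
integers, and we use integral flows after this scaling.
The hidden arcs carry at most $\Gamma(G) + 2f$ units in total, because their
tails receive flow only from explicit arcs and injections.
The offers and the slots of a push contribute $O(Nf)$ capacity, and
$f \le \Gamma(G)$.

In Section~\ref{sec:local}, multiplying by $m \le Z$ makes all capacities
integers, and $c \le 4\Gamma(G)$ throughout.

In Section~\ref{sec:cycles}, each of the $1/\epsilon$ levels of the recursion
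adds at most two inner nodes and multiplies the total capacity by at most $6K^4$.
Since $(6K^4)^{1/\epsilon} \le Z$ for large $Z$, every instance of $\Gap$ has size
$O(Z^2)$.
Subdividing and unrolling enlarge it only polynomially.
The ratio $N/m$ in every application of Lemma~\ref{lemma:wide} is $Z^{O(1)}$ as
well.

\section{Concluding Remarks}\label{sec:conclusion}

We have shown that the randomized demand query complexity of bipartite matching
is $n^{1+o(1)}$.
This closes, for randomized algorithms, the polynomial gap left
in~\cite{Nisan21,BBEMN22}.
We do not improve the deterministic bound of $O(n^{3/2})$.
Randomness enters only through the thresholds in Lemma~\ref{lemma:wide}, so a
deterministic version of that lemma would derandomize the whole algorithm.
Our $n^{o(1)}$ factor comes from a limiting argument, and we do not know whether
$O(n\polylog n)$ queries suffice.
We have also made full use of free computation, as our centers are distributions
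over exponentially many cuts.
Finally, it is natural to ask for the same bound when the buyers have numerical
values for the items and the goal is a maximum-weight matching.

\appendix

\section{Omitted Proofs}\label{appendix}

\subsection{Proofs of Lemmas in Section~\ref{sec:prelim}}

\begin{proof}[Proof of Lemma~\ref{lemma:boost}]
  Start with $x = 0$.
  If $\capa(\{s\}) \le \Delta$, we are done.
  Otherwise let $f$ be the largest power of two not exceeding $\capa(\{s\})$.
  We maintain that $f \ge \Delta/2$ and that $G_x$ has a cut of capacity less
  than $2f$.
  Call the procedure repeatedly.
  When it returns a flow, add that flow to $x$.
  This happens at most $2\kappa$ times for each value of $f$.
  When it returns a cut $S$, we have $\capa(S) - |x| < f$.
  If $f \le \Delta$ or $f = 1$, this integer is at most $\Delta$ and we stop.
  Otherwise we halve $f$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:trivial}]
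  For $\General$, query every pair of inner nodes.

  For $\Local$, repeat the following.
  Augment the current flow along simple paths until it is maximum in the known
  subnetwork, and let $S$ be the set reachable from $s$ by known residual arcs.
  Query the nodes of $S \cap L$ until one reveals an arc leaving $S$.
  If none does, the flow is maximum and $S$ is a minimum cut.

  Let $A$ be the set of inner nodes that ever belong to $S$.
  The flow on arcs into $t$ never decreases, so at the end all arcs from $A$ to
  $t$ are saturated.
  The flow has value at most $N\gamma$, and hence $|A| \le 2N$.
  If $(u,v)$ is revealed and $u$ belongs to $S$ in a later iteration, then
  $v \in A$.
  Thus each node of $A$ reveals at most $|A| + 1$ arcs.
  There are $O(N^2)$ iterations of $O(N)$ queries each.
\end{proof}

\subsection{Proof of the Claim in Section~\ref{sec:wide}}

We show that the distance between two stable terminals cannot collapse, and that
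the difference of their probabilities changes by much less than that distance.

\begin{proof}[Proof of Claim~\ref{claim:stable}]
  The probabilities of $s$ and $t$ do not change.
  Let $u$ be a stable terminal.
  By convexity, every term $\varphi$ of~\eqref{eq:psi} satisfies
  $\varphi(\mu) + \varphi(\mu') - 2\varphi(\bar\mu) \le \eta^2$.
  For the first term this reads $(p'(u) - p(u))^2/2 \le \eta^2$, which proves the
  first assertion.

  For $D \in \mathcal{D}$, let $\pi_u$ be the probability distribution on pairs
  $(w, \xi)$ proportional to the summands of~\eqref{eq:phi}, and define $\pi'_u$
  likewise from $\mu'$.
  If $p(u) \ge 1/4$, then the probability of $u$ is at least $1/8$ under each of
  $\mu$, $\mu'$, and $\bar\mu$.
  So each maximum in~\eqref{eq:psi} equals its second argument at all three
  points.
  A summand of~\eqref{eq:phi} at $\bar\mu$ is the geometric mean of its values at
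  $\mu$ and $\mu'$.
  Therefore
  \begin{equation}\label{eq:hellinger}
    \eta^2 \ge \Phi_{u,D}(\mu) + \Phi_{u,D}(\mu') - 2\Phi_{u,D}(\bar\mu)
    = -2\ln\sum\sqrt{\pi_u\pi'_u}
    \ge \sum\Bigl(\sqrt{\pi_u} - \sqrt{\pi'_u}\Bigr)^2.
  \end{equation}
  By Cauchy--Schwarz, $\pi_u$ and $\pi'_u$ are at total variation distance at
  most $\eta$.

  We need two further facts.
  First, call $w$ \emph{near} $u$ if $d(u,w) \le 4\ell D$.
  Each other summand of~\eqref{eq:phi} is at most
  $e^{-4\ell(1-\beta)} = e^{1-4\ell}$, and there are at most $e^\ell$ summands.
  As $\ell > 2$, the nodes near $u$ have probability at least $0.99$ under
  $\pi_u$.
  Second, corresponding exponents in $\Phi_{u,D}$ and $\Phi_{v,D}$ differ by at
  most $2d(u,v)/D$.
  Hence, pointwise,
  \begin{equation}\label{eq:compare}
    \pi_u \le e^{4d(u,v)/D}\,\pi_v
    \qquad\text{and}\qquad
    \pi'_u \le e^{4d'(u,v)/D}\,\pi'_v.
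  \end{equation}

  Now let $u$ and $v$ be as in the second assertion, and write
  $d_0 = d(u,v) \ge p(u) - p(v) \ge \delta_0/2$.
  Inequality~\eqref{eq:hellinger} holds for both of them.
  We use two different scales.

  First take $D \in \mathcal{D}$ with $d_0/(18\ell) < D \le d_0/(9\ell)$.
  No node is near both $u$ and $v$.
  So the nodes near $u$ have probability at least $0.99 - \eta \ge 0.9$ under
  $\pi'_u$ and at most $0.1$ under $\pi'_v$.
  By~\eqref{eq:compare}, $e^{4d'(u,v)/D} \ge 9 > e^2$, and thus
  \begin{equation}\label{eq:nocollapse}
    d'(u,v) \ge D/2 \ge d_0/(36\ell).
  \end{equation}

  Next take $D \in \mathcal{D}$ with $d_0 \le D < 2d_0$, and let
  $\zeta = 100\eta = 1/(1152\,\ell^2)$.
  A pair $(w,\xi)$ is \emph{disturbed} for $u$ if
  $|\ln(\pi'_u(w,\xi)/\pi_u(w,\xi))| > \zeta$.
  Such a pair contributes at least
  $(1 - e^{-\zeta/2})^2\pi_u(w,\xi) \ge \zeta^2\pi_u(w,\xi)/16$ to the last sum
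  in~\eqref{eq:hellinger}.
  So the pairs disturbed for $u$ have probability at most
  $16\eta^2/\zeta^2 = 0.0016$ under $\pi_u$, and the same holds for $v$ under
  $\pi_v$.

  If $w$ is near $u$, then $\beta|p(u) - p(w)|/D \le 1$, so $\pi_u(w,1)$ and
  $\pi_u(w,-1)$ are within a factor $e^2$ of each other.
  With~\eqref{eq:compare}, this gives, for either sign $\xi$,
  \[
    \pi_u(w,1) + \pi_u(w,-1) \le 9\,\pi_u(w,\xi) \le 500\,\pi_v(w,\xi).
  \]
  The nodes near $u$ that occur in a pair disturbed for $u$ or $v$ therefore have
  probability at most $509 \cdot 0.0016 < 0.99$ under $\pi_u$.
  Hence some node $w$ occurs in no disturbed pair.
  We have
  \[
    \ln\frac{\pi_u(w,-1)}{\pi_u(w,1)} = \frac{2\beta\,(p(u) - p(w))}{D},
  \]
  and the left side changes by at most $2\zeta$ when $\mu$ is replaced by $\mu'$.
  So $p(u) - p(w)$ changes by at most $\zeta D/\beta$, and likewise for
  $p(v) - p(w)$.
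  Since $p(u) \ge p(v)$, it follows that
  \begin{equation}\label{eq:noshift}
    p'(u) - p'(v) \ge -2\zeta D/\beta \ge -16\ell\zeta d_0 = -d_0/(72\ell).
  \end{equation}
  Combining~\eqref{eq:nocollapse} and~\eqref{eq:noshift},
  \[
    q'(u,v) = \frac{d'(u,v) + p'(u) - p'(v)}{2} \ge \frac{d_0}{144\ell}
    \ge \frac{p(u) - p(v)}{\Lambda}. \qedhere
  \]
\end{proof}

\subsection{Proof of the Lemma in Section~\ref{sec:cycles}}

The \emph{cut-matching game} is played on an even number $\nu$ of tokens.
In each round, the cut player splits the tokens into two equal halves, and the
opponent answers with a perfect matching between the halves.

\begin{lemma}[Khandekar, Rao, and Vazirani~\cite{KRV09}]\label{lemma:krv}
  There are an absolute constant $\psi > 0$ and a strategy for the cut player
  with the following property.
  After $O(\log^2\nu)$ rounds, whatever the answers, every set $J$ of at most
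  $\nu/2$ tokens is left by at least $2\psi|J|$ matching edges, counted with
  multiplicity.
\end{lemma}

The strategy in~\cite{KRV09} is randomized and succeeds with high probability
against every opponent.
The game is finite and has perfect information, so a strategy that always
succeeds exists, and we can compute it at no cost.
Playing in both directions and completing the matchings with fake arcs, as we do
below, are standard devices (see, e.g.,~\cite{BPS20}).
The next claim removes the fake arcs.

\begin{claim}\label{claim:prune}
  Consider a directed multigraph on $2y$ tokens with unit capacities.
  Suppose that every set $J$ with $|J| \le y$ has at least $\psi|J| - \phi$
  outgoing arcs and at least $\psi|J| - \phi$ incoming arcs, where
  $0 \le 4\phi/\psi \le y$.
  Then there is a set $J^*$ of at most $4\phi/\psi$ tokens such that every
  function $g$ with sum zero and values in $[-1,1]$ that vanishes on $J^*$ can be
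  routed with congestion $2/\psi$.
\end{claim}

\begin{proof}
  Let $\out(J)$ count the arcs leaving $J$.
  Choose $J_1$ to maximize $\frac{\psi}{2}|J| - \out(J)$ subject to $|J| \le y$.
  The maximum is non-negative, so
  $\psi|J_1| - \phi \le \frac{\psi}{2}|J_1|$ and $|J_1| \le 2\phi/\psi$.
  We show that $\out(J) \ge \frac{\psi}{2}|J \setminus J_1|$ whenever
  $|J| \le y$.
  If $|J \cup J_1| \le y$, the choice of $J_1$ gives
  \[
    \tfrac{\psi}{2}|J \setminus J_1| \le \out(J \cup J_1) - \out(J_1)
    \le \out(J).
  \]
  Otherwise $|J| \ge y - 2\phi/\psi \ge 2\phi/\psi$, and
  $\out(J) \ge \psi|J| - \phi \ge \frac{\psi}{2}|J|$.

  Define $J_2$ in the same way for incoming arcs, and let $J^* = J_1 \cup J_2$.
  For any token set $J$ with complement $\bar J$, the sum of $g$ over $J$ is at
  most $\min(|J \setminus J_1|, |\bar J \setminus J_2|)$.
  One of $J$ and $\bar J$ has at most $y$ tokens, so this is at most
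  $\frac{2}{\psi}\out(J)$.
  The max-flow min-cut theorem gives the routing.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:decompose}]
  We process node sets $P$ recursively, beginning with $V \cup \{s,t\}$.
  Let $Y_P$ be the set of arcs of $Y$ inside $P$, let $y = |Y_P|$, and let
  $\Gamma_P \ge y$ be the number of explicit arcs inside $P$.
  If $y \le 3K^6\Gamma_P/h$, we make $P$ a part and add $Y_P$ to $Y'$.
  Property~(c) is trivial for such parts, and together they contribute at most
  $3K^6\Gamma/h$ arcs to $Y'$.

  Otherwise, place a token at each end of each arc of $Y_P$, and follow the
  strategy of Lemma~\ref{lemma:krv} on these $2y$ tokens for
  $\rho = O(\log^2 Z)$ rounds.
  In each round we do the following for both orderings $(A, B)$ of the two
  halves.
  Take the arcs inside $P$, with the explicit capacities multiplied by $K^4$.
  Add a new source with a unit arc to the location of each token of $A$, and a
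  new sink with a unit arc from the location of each token of $B$.
  Call $\Gap(h)$.
  Its additive error is at most $3K^4\Gamma_P/h < y/K^2$.
  There are two cases.

  \begin{enumerate}
    \item \emph{Some call returns a flow of value less than $(1 - 2/K^2)y$.}
      Then its cut has capacity less than $(1 - 1/K^2)y$.
      Let $S \subseteq P$ be the set of inner nodes of this cut.
      More than $y/K^2$ tokens of $A$ lie in $S$, and more than $y/K^2$ tokens of
      $B$ lie in $P \setminus S$.
      So each of the two sets contains at most $(1 - 1/(2K^2))y$ arcs of $Y$.
      The arcs from $S$ to $P \setminus S$ are all explicit, and there are at
      most $y/K^4$ of them.
      We add them to $Y'$, place $P \setminus S$ before $S$, and recurse on both
      sets.
      This maintains~(b).

    \item \emph{Every call returns a flow of value at least $(1 - 2/K^2)y$.}
      A path decomposition of each flow gives a matching directed from $A$ to
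      $B$, whose arcs correspond to known paths inside $P$ of total congestion at
      most $K^4$.
      Complete it to a perfect matching with at most $2y/K^2$ \emph{fake} arcs.
      One of the two matchings of each round is our answer in the game.
      In the union of all $2\rho$ directed matchings, every token has equal
      in-degree and out-degree.
      By Lemma~\ref{lemma:krv}, every $J$ with $|J| \le y$ thus has at least
      $\psi|J|$ outgoing and $\psi|J|$ incoming arcs.

      Delete the fake arcs and apply Claim~\ref{claim:prune} with
      $\phi = 4\rho y/K^2$, for which $4\phi/\psi \le y/(2K)$.
      We make $P$ a part and add to $Y'$ the at most $y/(2K)$ arcs of $Y_P$ that
      have a token in $J^*$.
      A function $g$ as in~(c) can be distributed over the tokens outside $J^*$
      with values in $[-1,1]$.
      Routing it in the token graph and replacing arcs by their paths gives
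      congestion at most $(2/\psi) \cdot 2\rho K^4 \le K^5$.
  \end{enumerate}

  The recursion has depth $O(K^2\log Z)$, and the sets at any one depth are
  disjoint.
  Hence the first case adds at most $O(K^2\log Z) \cdot |Y|/K^4 \le |Y|/(2K)$
  arcs to $Y'$ in total.
  The second case adds at most $|Y|/(2K)$, which proves~(a).
  Each set causes at most $2\rho$ calls, so all calls together have
  $O(K^2\log^3 Z) \cdot (N+2) \le K^3(N+2)$ inner nodes.
\end{proof}

\end{document}
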